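\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newcommand{\BP}{{\mathbb{P}}}
\newcommand{\BR}{{\mathbb{R}}}
\newcommand{\BZ}{{\mathbb{Z}}}
\newcommand{\CT}{{\mathcal{T}}}
\newcommand{\diam}{{\rm diam}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{The scaling limit of the planar minimal spanning tree has no points of degree four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every point in the scaling limit of the planar minimal spanning
tree has degree at most three. This holds for all subsequential limits on the
square lattice, and for the limit on the triangular lattice constructed by
Garban, Pete and Schramm. Those authors proved the bound four and left open
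whether it is attained. Our result follows from a polynomial estimate, uniform
in the mesh, for the probability that some annulus of large modulus is crossed
by four disjoint branches. The proof does not use conformal invariance.
\end{abstract}

\section{Introduction}

The study of continuum limits of planar spanning trees began with Aizenman,
Burchard, Newman and Wilson (\cite{ABNW}). They constructed subsequential limits
of the uniform and the minimal spanning tree, and proved that the degrees of
all points are bounded by a deterministic constant, which they left
undetermined. For the uniform spanning tree, Schramm (\cite{Schramm}) showed
that the maximal degree is three. His proof rests on Wilson's algorithm, which
is not available for the minimal spanning tree. Much later, Garban, Pete and
Schramm (\cite{GPS}) proved that the minimal spanning tree on the triangular
lattice has a unique scaling limit. They also showed that no point has degree
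five or more, that no branch is pinched, and that there are at most countably
many points of degree four. Whether such points exist was left open, and to our
knowledge it has remained so.

The purpose of this paper is to show that they do not exist. Since the set in
question is countable, its dimension carries no information. A similar
difficulty was met by Broman (\cite{Broman}), who proved that a large class of
scale invariant Poisson fractals are empty at the critical intensity. His key
observation (\cite[Lemma 2.1]{Broman}, with a precursor in \cite{BJT}) concerns a
random set that is confined to a bounded number of boxes at many scales. By the
FKG inequality, each such scale has a fixed chance of destroying the set, and so
the set is empty. We apply this idea to the branch points of the minimal
spanning tree. For another approach to random sets of dimension zero, in the
setting of Brownian motion, see \cite{GLLQ}.

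\medskip

We consider two models, both with edges of length one.
\begin{itemize}
\item In the {\em bond model} of \cite{ABNW}, the edges $e$ of $\BZ^2$ carry
independent labels $U(e)$, uniform on $[0,1]$, and are ordered by their labels.
\item In the {\em site model} of \cite{GPS}, the sites of the triangular
lattice carry independent uniform labels. An edge $e=\{x,y\}$ has the label
$U(e)=\max(U(x),U(y))$. Edges are ordered by their labels, and ties are broken
by $\min(U(x),U(y))$.
\end{itemize}
The minimal spanning tree $\CT$ consists of the edges that are not the largest
edge of any cycle. The duals of the remaining edges form the dual tree $\CT^*$.
We write $B(x,r)$ for the closed disc with centre $x$ and radius $r$. Our first
main result is the following.

\begin{theorem} \label{thm:four}
In both models there are constants $c>0$ and $C<\infty$ with the following
property. For $1\le n\le N$, the probability that for some $x\in B(0,N)$ the tree
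$\CT$ contains four edge-disjoint paths from $B(x,n)$ to the complement of
$B(x,N)$ is at most $C(n/N)^c$. The same holds for $\CT^*$.
\end{theorem}

A scaling limit in the sense of \cite{ABNW} is a random collection of immersed
trees. An immersed tree is a continuous map $f$ from a finite tree $\tau$ to
$\BR^2\cup\{\infty\}$, which we parametrize so that it is not constant on any
arc. Its degree at $x$ is $\sum_{\xi:f(\xi)=x}\deg_\tau(\xi)$, where interior
points of edges have degree two. The list of summands is called the degree type.
The degree of $x$ in the scaling limit is the supremum of its degrees over the
collection. Our second main result is the following.

\begin{theorem} \label{thm:degree}
In every subsequential scaling limit of the bond model, and in the scaling limit
of the site model, almost surely every point of $\BR^2$ has degree at most three.
\end{theorem}
\noindent
{\bf Remarks:} The bound is optimal, since branching does occur (see
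\cite{ABNW}). Of the five degree types with sum four, the type $(2,2)$ was
excluded in \cite{GPS}. The new cases are $(4)$, $(3,1)$, $(2,1,1)$ and
$(1,1,1,1)$.

It is also asked in \cite{GPS} whether there are points of type $(2,1)$, the
so-called figures of six. These have degree three, and we do not decide whether
they exist.

\medskip

Let us describe the argument. Three fixed vertices span a subtree $T$ with at
most one branch point. Raising labels away from $T$ does not change $T$. Hence,
even after conditioning on $T$, every scale around the branch point has a fixed
chance of carrying a barrier of high labels which can only be passed along $T$.
This excludes a fourth arm at that point. We then show that four crossings force
a branch point of $\CT$ or of $\CT^*$, and that all such branch points are
generated by a bounded number of triples of vertices. These last two steps use
the absence of pinching. That idea is due to \cite{GPS}, but we need a
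quantitative version for both trees, and so we include a proof.

In Section \ref{sec:models} we collect notation and prove the barrier lemma.
Theorem \ref{thm:four} is proved in Section \ref{sec:four} and Theorem
\ref{thm:degree} in Section \ref{sec:degree}. Section \ref{sec:examples}
contains two applications.

\section{Models and preliminary results} \label{sec:models}

Throughout, $c$ and $C$ denote positive constants that may change from line to
line. We let $A(x;r,R)=\{y:r\le|y-x|\le R\}$. Paths are regarded as simple curves
in the plane. A {\em crossing} of an annulus is a path in it that joins the two
boundary circles. The {\em cells} are the carriers of the independent labels,
that is, edges in the bond model and sites in the site model.

A dual edge inherits the label of the edge it crosses. An edge is
{\em $t$-open} if its label is at most $t$, and {\em $t$-closed} otherwise. In the
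site model, consider the edges crossed by a $t$-closed dual path. Their higher
endpoints form a connected set of sites with labels above $t$, and we call these
the sites of the dual path. Conversely, a $t$-closed dual path runs along any
path of such sites.

\subsection{The two trees}

Almost surely, both $\CT$ and $\CT^*$ are spanning trees (see \cite{AM,GPS}). We
write $[u,v]$ for the path between two points of the same tree. For an edge $e$
of either tree, let $C_e$ be the cycle that the dual edge $e^*$ forms with the
other tree. This Jordan curve meets the tree of $e$ only at the midpoint of $e$.
It therefore separates the two parts into which $e$ cuts that tree. Furthermore,
\begin{equation} \label{eqn:cycle}
U\ge U(e)\textrm{ on }C_e\ \textrm{ if }e\in\CT,\qquad
U\le U(e)\textrm{ on }C_e\ \textrm{ if }e\in\CT^*.
\end{equation}
The second claim holds since the largest edge of a cycle is not in $\CT$. For
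the first, any edge other than $e$ that is crossed by $C_e$ is the largest edge of
some primal cycle. That cycle crosses $C_e$ again, at a smaller edge. Thus $e$ is
the smallest edge crossed by $C_e$.

Each pair $e,e^*$ forms the two diagonals of a quadrilateral of diameter one,
which we call a {\em tile}. Exactly one of these diagonals belongs to
$\CT\cup\CT^*$. In every tile, draw the two segments that are parallel to this
diagonal and join midpoints of adjacent sides. Together they form the
{\em contour}, which separates the two trees and contains no closed loop.

Let $\hat B(x,b)$ be the union of the tiles meeting the interior of $B(x,b)$, with
any holes filled in. It is a closed Jordan domain lying between $B(x,b)$ and
$B(x,b+1)$. Primal and dual vertices alternate on its boundary. Inside it, the
contour consists of disjoint {\em chords}, which cut the domain into {\em faces}.
Each face contains exactly one component of the restriction of $\CT$ or $\CT^*$ to
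the domain, and we call it primal or dual accordingly. Every chord is flanked by
a path of $\CT$ on one side and by a path of $\CT^*$ on the other. These paths stay
within distance one of the chord, and end at the boundary vertices next to its
ends.

\subsection{Percolation estimates}

An {\em arm at level $t$} is a crossing that is primal and $t$-open (type $P$) or
dual and $t$-closed (type $D$). Let $\pi_4(n)$ be the probability of four
alternating arms at level $1/2$ from a cell to distance $n$. We use the following
classical facts. There are numbers $p_m>1/2$, non-increasing in $m\ge1$, such that
with $I_m=[1-p_m,p_m]$ the following hold whenever $1\le n\le n'\le m$ and $t\in I_m$.
\begin{itemize}
\item[(P1)] The probability that $A(x;m,R)$ has a $p_m$-closed dual crossing or a
$(1-p_m)$-open primal crossing is at most $Ce^{-cR/m}$.
\item[(P2)] We have $|I_m|\,n^2\pi_4(n)\le C(n/m)^c$ and $\pi_4(2n)\ge c\pi_4(n)$.
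\item[(P3)] The probability of four alternating arms at level $t$ in $A(x;n,n')$
is at most $C\pi_4(n')/\pi_4(n)$.
\item[(P4)] For some $\kappa>0$, the probability of six arms at level $t$ in
$A(x;n,n')$, using disjoint sets of cells and with cyclic order $PPDPPD$,
$DDPDDP$ or $PDPDPD$, is at most $C(n/n')^{2+\kappa}$.
\end{itemize}
Here $p_m$ is chosen so that its correlation length is of order $m$. The
statements follow from Kesten's near-critical theory (\cite{Kesten87}, see also
\cite{Nolin}), the fact that the five-arm exponent equals two
(\cite{Nolin} and the appendix of \cite{SS}), and Reimer's inequality
(\cite{Reimer}). In the bond model we only need (P3) and (P4) for $t=1/2$. We also
use the Russo--Seymour--Welsh (RSW) theorem. It bounds the probability of crossing
a rectangle the long way from below in terms of that of crossing it the short
way, uniformly in the scale and in the level (see \cite[Chapter 6]{Kesten82}).

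\subsection{Barriers around a branch point}

The next lemma is our version of the extinction argument of \cite{Broman}. The
{\em median} of three points in a tree is the unique point common to the three
paths between them.

\begin{lemma} \label{lemma:barrier}
There is a constant $c_0>0$ such that the following holds for $1\le a\le N$ and
$\sqrt{aN}\le b\le N$. Fix three vertices of one of the two lattices. Let $T$ be the
subtree that they span in the corresponding tree, and let $v$ be their median. Let
$E$ be the event that $v\in B(0,3N)$, that $T\not\subset B(v,b)$, and that the same
tree contains a crossing of $A(v;a,b)$ at distance more than $5$ from $T$. Then
\[
\BP(E)\le C(a/N)^{c_0}.
\]
\end{lemma}
\begin{proof}
We treat $\CT$. For $\CT^*$, interchange primal and dual, open and closed, and
increasing and decreasing. We may assume that $N/a$ is large. Put
$\rho_k=100^ka$ for $1\le k\le l$, where $l$ is the largest integer with
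$10\rho_l\le b$. Then $l\ge c\log(N/a)$.

Fix a small $\eta>0$, and let $z\in a\BZ^2\cap B(0,4N)$. By continuity, there is a
level $t_{z,k}$ such that with probability exactly $\eta$, at least one of the annuli
\[
A(z;\rho_k,2\rho_k),\qquad A(z;5\rho_k,6\rho_k)
\]
has a $t_{z,k}$-closed dual crossing. We say that $k$ is {\em good} for $z$ if neither
has one. These events are independent for different $k$. The probability that
some $z$ has fewer than $l/2$ good indices is thus at most
$C(N/a)^2\,2^l\eta^{l/2}$. We choose the constant $\eta$ so that this is at most $Ca/N$.

A crossing as above must cross one of a bounded number of rectangles, of size
comparable to $\rho_k$, the short way. By the RSW theorem there is therefore an
$\alpha=\alpha(\eta)>0$ such that the middle annulus $A(z;3\rho_k,4\rho_k)$ contains a
$t_{z,k}$-closed dual circuit around $z$ with probability at least $\alpha$.

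Now fix a possible value $\tau$ of $T$ whose median $v$ is in $B(0,3N)$. Choose $z$ as
above with $|z-v|\le a$. Let $F_k$ be the event that the $k$th middle annulus
contains a dual circuit around $z$ on which every edge at distance more than $2$
from $\tau$ is $t_{z,k}$-closed. Let $W$ be the set of cells that determine the labels
of the dual edges lying in the middle annuli at distance more than $2$ from $\tau$.
We condition on all labels outside $W$, and write $\BP_W$ for the conditional law.
This determines the good indices. Under $\BP_W$ the events $F_k$ are independent and
increasing, and each has probability at least $\alpha$.

The event $\{T=\tau\}$ equals $\{\tau\subset\CT\}$. It says that no edge of $\tau$ is
the largest edge of a cycle, so it is increasing in the labels in $W$. The FKG
inequality gives
\[
\BP_W(T=\tau,\ F_k\textrm{ fails for all good }k)
\le(1-\alpha)^{l/2}\,\BP_W(T=\tau)
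\]
whenever at least $l/2$ indices are good. We take expectations and sum over
$\tau$. It follows that, outside an event of probability at most
$Ca/N+(1-\alpha)^{l/2}$, the condition $v\in B(0,3N)$ implies that $F_k$ holds for
some good $k$.

It remains to see that $E$ cannot occur in that case. The crossing in the
definition of $E$ would meet the circuit from $F_k$ at an edge $e\in\CT\setminus T$
with $U(e)>t_{z,k}$. By \eqref{eqn:cycle} the cycle $C_e$ is $t_{z,k}$-closed. Since
$k$ is good, $C_e$ lies in the interior of $A(z;\rho_k,6\rho_k)$. It also separates
the two ends of the crossing, so it surrounds $B(z,\rho_k)$, which contains $v$.
As $T$ joins $v$ to the complement of $B(v,b)$, it meets $C_e$. But $\CT$ meets $C_e$
only at $e$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:four}} \label{sec:four}

We first bound the probability of a pinch. We then locate a branch point near
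any four crossings, and finally apply Lemma \ref{lemma:barrier} to it.

\subsection{Pinches}

One of the two trees has a {\em pinch at $(x;a,b)$} if it contains points
$u,u'\in B(x,a)$ with the following two properties. Each of $u,u'$ lies on a path
of the tree with both ends at distance at least $b$ from $x$. Moreover, $[u,u']$
contains a point at distance at least $b$ from $x$. A pinch persists if $a$ is
increased or $b$ is decreased.

\begin{proposition} \label{prop:pinch}
There is a constant $K_0\ge3$ such that the following holds if $1\le a\le b\le N$ and
$a/N\le(b/N)^{K_0}$. The probability that $\CT$ or $\CT^*$ has a pinch at $(w;a,b)$
for some $w\in B(0,3N)$ is at most $Cb/N$.
\end{proposition}

A pinch produces six crossings, but a few of their edges may be on the wrong
side of the level $1/2$. We deal with these by summing over the scales at which
they occur, in the spirit of the stability arguments of \cite{Kesten87,GPS2}.
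Given a centre $z$, write $A_k=A(z;2^k,2^{k+1})$.

\begin{lemma} \label{lemma:scales}
Let $10\le k_0<k_1$, and let $f>0$ be non-increasing with $f(k+1)\ge cf(k)$. For
$k_0\le i<j\le k_1$, let $H_{ij}$ be an event determined by the cells within distance
$2$ of $A(z;2^i,2^j)$, with $\BP(H_{ij})\le Cf(j)/f(i)$. Let $D_k$ be determined by the
cells in $A_{k-1}\cup A_k\cup A_{k+1}$. Let $H$ be the event that $H_{ij}$ holds whenever
none of $D_i,\ldots,D_{j-1}$ holds. Then, for some $C'=C'(c,C)$,
\[
\BP(H)\le C'\,\frac{f(k_1)}{f(k_0)}\prod_{k=k_0}^{k_1-1}\big(1+C'\BP(D_k)\big).
\]
\end{lemma}
\begin{proof}
Among the indices $k$ for which $D_k$ holds, choose a maximal set $S$ whose elements
differ by at least $4$. Remove from $\{k_0,\ldots,k_1-1\}$ the at most $7|S|$ indices
within distance $3$ of $S$. At most $|S|+1$ intervals remain. On $H$, the event
$H_{ij}$ holds for each such interval $\{i,\ldots,j-1\}$. For fixed $S$, these events
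and the events $D_k$ with $k\in S$ are independent. Their joint probability is at
most $(C')^{|S|+1}(f(k_1)/f(k_0))\prod_{k\in S}\BP(D_k)$. Now sum over $S$.
\end{proof}

Fix $m$ and $t\in I_m$. A primal edge is {\em wrong} if it is $t$-closed, and a dual
edge is wrong if it is $t$-open. A primal or dual path $\pi$ is
{\em $(m,t)$-regular} if every wrong edge $e$ of $\pi$ satisfies two conditions.
Firstly, $U(e)\in I_m$. Secondly, some path of the other lattice without wrong
edges crosses $\pi$ at $e$ and nowhere else, and has both ends at distance at least
$\diam(\pi)$ from the midpoint of $e$. Paths without wrong edges are regular, and so
are subpaths of regular paths.

An edge $e$ is a {\em $\rho$-defect} if it is a wrong edge of a regular path with
both ends at distance at least $\rho$ from the midpoint of $e$. By truncating the
paths involved, we see that for $\rho\ge10$ this event is determined by the cells
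within distance $4\rho$ of $e$. From now on, $D_k$ denotes the event that some edge
meeting $A_k$ is a $2^{k-4}$-defect. It is local in the sense of Lemma
\ref{lemma:scales}.

\begin{lemma} \label{lemma:defect}
There is a constant $c_1\in(0,1/20)$ such that $\BP(D_k)\le C(2^k/m)^c$ whenever
$t\in I_m$ and $2^{10}\le2^k\le c_1m$.
\end{lemma}
\begin{proof}
Let $\beta(\rho)$ be the largest probability that a given edge is a $\rho$-defect.
Then $\BP(D_k)\le C4^k\beta(2^{k-4})$. By (P2), it is enough to find $C_1$ and $c_1$
such that
\begin{equation} \label{eqn:beta}
\beta(\rho)\le C_1|I_m|\pi_4(\rho)\qquad\textrm{for }\rho=2^j\le c_1m.
\end{equation}
We use induction on $j$. For $j\le11$ we simply use that
$\BP(U(e)\in I_m)\le2|I_m|$.

Let $j>11$, let $e$ be a $\rho$-defect, and centre the annuli at its midpoint. Then
$U(e)\in I_m$, and four alternating regular paths lead from $e$ to distance $\rho$. If
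$10\le k<j-1$, any wrong edge of these paths that meets $A_k$ is a
$2^{k-4}$-defect. Hence the event $H$ of Lemma \ref{lemma:scales} holds with $k_0=10$,
$k_1=j-1$ and the four-arm events at level $t$. This event is independent of
$U(e)$. By (P2), (P3) and the induction hypothesis,
\[
\beta(\rho)\le C|I_m|\pi_4(\rho)\exp\Big(C\sum_{k=10}^{j-2}4^k\beta(2^{k-4})\Big)
\le C|I_m|\pi_4(\rho)\exp\big(CC_1c_1^{\,c}\big),
\]
where $C$ and $c$ do not depend on $C_1$ or $c_1$. We obtain \eqref{eqn:beta} by
choosing first $C_1$ large and then $c_1$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pinch}]
We may assume that $b/N$ is small. Put $m=b^2/N$, so that $m/a$ and $b/m$ are both
large. Let $G$ be the event that no $p_m$-closed dual path and no $(1-p_m)$-open
primal path of diameter at least $b/10$ meets $B(0,5N)$. By (P1),
\[
\BP(G^c)\le C(N/m)^2e^{-cb/m}\le Cb/N.
\]
A pinch at $(w;a,b)$ gives a pinch at $(z;2a,b/2)$ for some
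$z\in a\BZ^2\cap B(0,4N)$. We will show that for each such $z$,
\begin{equation} \label{eqn:onepinch}
\BP\big(G,\textrm{ there is a pinch at }(z;2a,b/2)\big)\le C(a/m)^{2+\kappa}.
\end{equation}
The sum over $z$ is then at most $C(a/N)^\kappa(N/b)^{4+2\kappa}$, which is at most
$Cb/N$ if $K_0$ is large.

Assume that $G$ holds. Consider a path of either tree with both ends at distance
at least $b/4$ from $z$, and an edge $e$ of it in $B(z,m)$. The cycle $C_e$ surrounds
one of the ends, so it reaches distance $b/5$ from $e$. By \eqref{eqn:cycle} we get
$U(e)\le p_m$ if the path is primal, and $U(e)>1-p_m$ if it is dual. Moreover, if
$e$ is wrong at some level, then $C_e$ has no wrong edges at that level. Hence
\begin{equation} \label{eqn:regular}
\textrm{all subpaths in }B(z,m)\textrm{ are }(\mu,t)\textrm{-regular, for all }
\mu\le m\textrm{ and }t\in I_\mu.
\end{equation}

Suppose that $u,u'$ form a pinch at $(z;2a,b/2)$, and let $\hat B=\hat B(z,b/4)$.
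These points lie on paths $\sigma,\sigma'$ of their tree which run in $\hat B$ and have
their ends on $\partial\hat B$. The two paths lie in different faces, since $[u,u']$
leaves $\hat B$. Take the chord that bounds the face of $\sigma$ and separates it from
$\sigma'$. This chord is flanked by a path $\sigma''$ of the other tree, which separates
$\sigma$ from $\sigma'$ and therefore meets $B(z,2a)$. Follow each of the three paths
from both of its ends until it hits $B(z,3a)$. This gives six disjoint paths, in
the cyclic order $PPDPPD$ or $DDPDDP$, and \eqref{eqn:regular} applies to all of
them.

Let $k_0\ge10$ be minimal with $2^{k_0}\ge100a$, let $k_1$ be maximal with
$2^{k_1}\le c_1m$, and take $t=1/2$. If none of $D_i,\ldots,D_{j-1}$ holds, the six paths
contain six arms at level $1/2$ in $A(z;2^i,2^j)$. These arms use disjoint cells in
the bond model, and also for a pinch of $\CT$ in the site model. In these cases
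\eqref{eqn:onepinch} follows from (P4) and Lemmas \ref{lemma:scales} and
\ref{lemma:defect}, with $f(k)=2^{-(2+\kappa)k}$.

It remains to treat a pinch of $\CT^*$ in the site model. The arms from $\sigma$ are
separated from those from $\sigma'$ by open arms, but the two arms from $\sigma$ (or from
$\sigma'$) may share a site. Fix $\theta<1$ with $\theta(2+\kappa)>2$. Given $k$, put
$\mu=2^{\theta k}$, and call a site $s$ {\em $k$-bad} if one of the following holds.
\begin{itemize}
\item[(a)] The annulus $A(s;2,2^{k-3})$ has a $p_\mu$-closed dual crossing.
\item[(b)] We have $U(s)\in I_\mu$, and $A(s;2,2+c_1\mu)$ has six disjoint
$(\mu,U(s))$-regular crossings which are alternately primal and dual.
\end{itemize}
The probability of (a) is at most $Ce^{-c2^k/\mu}$ by (P1). The probability of (b)
is at most $C\mu^{-2-\kappa}$, as we see by conditioning on $U(s)$ and using (P4) and
Lemmas \ref{lemma:scales} and \ref{lemma:defect} around $s$. Let $D_k'$ be the event
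that some site within distance $2$ of $A_k$ is $k$-bad. Then $\BP(D_k')\le C2^{-ck}$,
and $D_k'$ is determined by the cells in $A_{k-1}\cup A_k\cup A_{k+1}$.

We claim that a shared site $s$ within distance $2$ of $A_k$ is $k$-bad. Suppose that
the two arms from $\sigma$ contain edges $e,e'$ of the hexagon around $s$, with
$U(e)=U(e')=U(s)>1/2$. Removing $e$ and $e'$ cuts $\sigma$ into three pieces, and the
middle one meets $B(z,3a)$. All three therefore reach distance $2^{k-2}$ from $s$.

Let $g$ be an edge of the middle piece. The primal cycle $C_g$ separates two
vertices of the hexagon, so it passes through $s$. By \eqref{eqn:cycle} we get
$U(g)\ge U(s)$. Hence (a) holds if $U(s)>p_\mu$.

Otherwise $U(s)\in I_\mu$. Each of the three pieces contains a crossing of
$A(s;2,2+c_1\mu)$, and these are regular by \eqref{eqn:regular}. Any two pieces are
separated by $C_e$ or $C_{e'}$, and both cycles are $U(s)$-open by
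\eqref{eqn:cycle}. Each of the three sectors between the dual crossings thus
contains a $U(s)$-open primal crossing, and (b) holds.

This proves the claim. We obtain \eqref{eqn:onepinch} by applying Lemma
\ref{lemma:scales} with $D_k\cup D_k'$ in place of $D_k$.
\end{proof}

\subsection{Finding a branch point}

The two lemmas of this subsection are deterministic, and they are symmetric in
the two trees.

\begin{lemma} \label{lemma:branch}
Let $2\le a<d<b-1$. Suppose that $\CT$ contains four disjoint crossings of
$A(x;a,b+1)$, no two of which are joined by a path of $\CT$ in $A(x;a-1,b+1)$.
Suppose also that neither tree has a pinch at $(x;a,d)$. Then
\begin{itemize}
\item[(i)] each tree contains four disjoint crossings of $A(x;a+1,b)$;
\item[(ii)] one of the trees contains three vertices at distance at least $b$ from
$x$ whose median lies in $B(x,d)$.
\end{itemize}
\end{lemma}
\begin{proof}
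Let $\hat B=\hat B(x,b)$. Follow the four crossings outwards and stop them at their
first points $z_1,\ldots,z_4$ on $\partial\hat B$. These points cut $\partial\hat B$ into four
arcs. Call a chord {\em deep} if it meets $B(x,a)$. Any other chord has both ends
in the same arc, since it cannot separate any $z_i$ from $B(x,a)$. Each arc contains
an even number of chord ends, because its endpoints are primal vertices. It
therefore contains an even number of ends of deep chords.

This number is not zero. Otherwise, the primal paths flanking the outermost
chords of the arc would join its two endpoints within $A(x;a-1,b+1)$. Hence there
are at least four deep chords. Moreover, following the dual path that flanks a
deep chord, we obtain from each arc a path of $\CT^*$ to $B(x,a+1)$. We stop these
paths when they reach that disc. They are separated from each other by $B(x,a)$
and the four primal crossings, and (i) follows.

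The faces that meet $B(x,a)$ are the vertices of a tree whose edges are the deep
chords. Adjacent faces have opposite types. Suppose that this tree is a path. It
has at least four edges, so its second and fourth faces have the same type and
are each bounded by two deep chords. In such a face, the path flanking one deep
chord separates it from the other, and hence meets $B(x,a)$. The two paths
obtained in this way belong to the same tree and are not joined in $\hat B$. This
gives a pinch at $(x;a,b)$, contrary to our assumption.

Some face is therefore bounded by three deep chords. Choose vertices
$y_1,y_2,y_3$ of this face on $\partial\hat B$, one between each two of these chords.
Each path $[y_i,y_j]$ separates two deep chords, so it meets $B(x,a)$. If $v$ is the
median, then at least two of the legs $[v,y_i]$ meet $B(x,a)$. Were $v$ outside
$B(x,d)$, these two legs would give a pinch at $(x;a,d)$. This proves (ii).
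\end{proof}

The next lemma allows us to take the three vertices from a fixed finite set. It
plays the role of the finiteness theorem of \cite{Schramm}.

\begin{lemma} \label{lemma:fat}
Let $1\le d,s\le b/10$. Let $y_1,y_2,y_3$ be vertices of one tree, at distance at least
$b$ from $x$, with median $v\in B(x,d)$. Let $M$ be a set of vertices of this tree.
Suppose that for every $w\in\partial B(x,b/2)$, the set $M$ meets $B(w,s)$ and the other
tree has no pinch at $(w;s,b/4)$. Then $v$ is the median of three vertices of $M$,
each at distance at least $b/4$ from $v$.
\end{lemma}
\begin{proof}
Let $e$ be the first edge of $[v,y_i]$, and let $\Omega$ be the side of $C_e$ that
contains $y_i$. The cycle $C_e$ separates $y_i$ from the other two vertices, so it
contains a point $y$ with $|y-x|\ge b$. This point splits the path $C_e\setminus e^*$
into two paths $C'$ and $C''$. The circle $\partial B(x,b/2)$ separates $e^*$ from $y$.
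Some arc of this circle therefore joins $C'$ to $C''$ within $\overline\Omega$.

Suppose that every point of the arc is within distance $s$ of $C'\cup C''$. By
connectedness, some point $w$ of the arc is within distance $s$ of both. The path
of the other tree from a point of $C'$ to a point of $C''$ passes through $y$. We thus
get a pinch at $(w;s,b/4)$, which is excluded.

Hence $B(w,s)\subset\Omega$ for some $w$ on the circle. Choose $u_i\in M\cap B(w,s)$.
Then $|u_i-v|\ge b/4$, and $[v,u_i]$ starts with $e$. The three first edges are
distinct, so $v$ is the median of $u_1,u_2,u_3$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:four}]
We treat $\CT$; the proof for $\CT^*$ is the same. Fix
$K>\max(K_0,7/c_0)$. We may assume that $\epsilon=n/N$ is small. Put
\[
r_j=N\epsilon^{K^{-j}},\qquad 1\le j\le49,
\]
so that $r_j/N=(r_{j+1}/N)^K$. All the ratios $r_1/n$, $r_{j+1}/r_j$ and $N/r_{49}$ are
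large. For each $k$ and each of the two lattices, fix a set $M_k$ of at most
$C(N/r_k)^2$ vertices that meets $B(w,r_k)$ for all $w\in B(0,3N)$. Consider the
following two properties.
\begin{itemize}
\item[(A)] Neither tree has a pinch at $(w;4r_j,r_{j+1}/4)$, for any $w\in B(0,3N)$
and $j<49$.
\item[(B)] For all $j<k$ and all triples of vertices from either set $M_k$, the
event $E$ of Lemma \ref{lemma:barrier} with $(a,b)=(r_j,r_{j+1})$ does not occur.
\end{itemize}
By Proposition \ref{prop:pinch} and Lemma \ref{lemma:barrier}, the probability
that (A) or (B) fails is at most
\[
C\sum_{j<49}\Big(\frac{r_{j+1}}{N}+\Big(\frac{N}{r_{j+1}}\Big)^6
\Big(\frac{r_j}{N}\Big)^{c_0}\Big)\le C\,\frac{r_{49}}{N}=C\epsilon^{K^{-49}}.
\]
We assume (A) and (B), together with the existence of $x$ and four paths as in
the theorem, and derive a contradiction.

Any two of the four paths are joined by a unique minimal path of $\CT$, which may
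be a single vertex. We call it their bridge. Every path of $\CT$ that joins the two
contains their bridge. There are six bridges, while the seven annuli
$A(x;r_i-1,r_{i+6}+1)$ with $i=1,8,\ldots,43$ are disjoint. One of these annuli thus
contains no bridge, and we fix the corresponding $i$.

By (A), Lemma \ref{lemma:branch} applies with $a=r_i$, $d=r_{i+1}$ and $b=r_{i+6}$. From
now on we work in the tree given by part (ii) of that lemma. By (A) and Lemma
\ref{lemma:fat} with $s=r_{i+5}$, there are $u_1,u_2,u_3\in M_{i+5}$ with median
$v\in B(x,r_{i+1})$ and $|u_l-v|\ge r_{i+6}/4$ for $l=1,2,3$. Let $T$ be the subtree that
they span.

Let $\pi$ be one of the four disjoint crossings of $A(x;r_i+1,r_{i+6})$ in this tree.
By (B), it contains points
\[
w_1\in A(v;r_{i+2},r_{i+3}),\qquad w_2\in A(v;r_{i+4},r_{i+5})
\]
within distance $5$ of points $w_1',w_2'\in T$. The ends of $\pi$ and the vertices
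$u_1,u_2,u_3$ are all at distance more than $r_{i+1}$ from $w_1$ and $w_2$. By (A) there
is no pinch at $(w_l;5,r_{i+1})$, and so $[w_l,w_l']\subset B(w_l,r_{i+1})$ for $l=1,2$.
Since
\[
[w_1,w_2]\subset[w_1,w_1']\cup[w_1',w_2']\cup[w_2',w_2]
\]
and $[w_1',w_2']\subset T$, we see that $\pi\cap T$ contains a crossing of
$A(v;2r_{i+3},r_{i+4}/2)$.

Thus $T$ contains four disjoint crossings of this annulus. Two of them lie on the
same leg $[v,u_l]$. Starting from $v$, this leg reaches distance $r_{i+4}/2$ and later
returns to a point $u'\in B(v,2r_{i+3})$. The points $v$ and $u'$ form a pinch at
$(v;2r_{i+3},r_{i+4}/2)$, which contradicts (A).
\end{proof}

\section{Proof of Theorem \ref{thm:degree}} \label{sec:degree}

In \cite{ABNW,GPS}, the rescaled tree $\delta\CT$ is described by the collections of
its subtrees spanned by $\ell$ points, for $\ell\ge1$. Immersed trees are compared in
the uniform distance up to reparametrization, and collections in the associated
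Hausdorff distance. We need only one consequence of convergence in this sense.
Any finite family of arcs with disjoint interiors in an immersed tree of the
limit is a uniform limit of edge-disjoint paths of the discrete trees.

\begin{proof}[Proof of Theorem \ref{thm:degree}]
By Skorokhod's theorem, we may assume almost sure convergence along a sequence
$\delta\to0$. Suppose that with positive probability some point $x\in\BR^2$ has degree
at least four. Some immersed tree then contains four non-constant arcs with
disjoint interiors, all starting at $x$. By countable additivity, there are
deterministic $R>0$ and $x_0\in\BR^2$ such that, with some probability $q>0$, this
happens with $x\in B(x_0,R/2)$ and with all four arcs leaving $B(x,2R)$.

Let $0<r<R$. On this event, for all small $\delta$ the tree $\delta\CT$ contains four
edge-disjoint paths from $B(x,r)$ to the complement of $B(x,R)$. We translate by a
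lattice vector and apply Theorem \ref{thm:four} with $n=r/\delta$ and $N=R/\delta$.
Fatou's lemma gives $q\le C(r/R)^c$. Letting $r\to0$ we get $q=0$, a contradiction.
\end{proof}

\section{Examples} \label{sec:examples}

We end with two related objects to which the results apply.

\begin{example}
Invasion percolation.
\end{example}
\noindent
Start from a vertex, and repeatedly add the smallest edge that joins the current
tree to a new vertex. Each added edge is the smallest edge of a finite cut, so it
belongs to $\CT$. Theorem \ref{thm:four} therefore holds for the invasion tree. By
the argument of Section \ref{sec:degree}, no scaling limit of this tree has a
point of degree four or more in $\BR^2$.

\begin{example}
The Peano curve of the minimal spanning tree.
\end{example}
\noindent
The contour of Section \ref{sec:models} is the space-filling curve that runs
between $\CT$ and $\CT^*$. Suppose that it contains seven disjoint crossings of
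$A(x;n,N)$. They cut the annulus into seven sectors. Each crossing is flanked, in
one of its two adjacent sectors, by a path of $\CT$ that crosses $A(x;n+2,N-2)$. At
least four sectors thus contain such a path. By Theorem \ref{thm:four}, with
probability at least $1-C(n/N)^c$ the curve contains at most six disjoint crossings
of $A(x;n,N)$, simultaneously for all $x\in B(0,N/2)$.

\end{document}
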